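\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ep}{\varepsilon}

\title{Strong Banach property (T) for all higher rank groups and lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that higher rank groups and their lattices have Lafforgue's strong property (T) with respect to every class of Banach spaces of nontrivial type, in the two-step form introduced by de la Salle. Over the reals this was known, by recent work of Yao, when the Lie algebra contains $\mathfrak{sl}_3$. It was open for groups such as $\Sp_4(\R)$, $\mathrm{SO}(2,n)$ and $\Sp_4(\Z)$. We also find all connected Lie groups, and all lattices in them, that have strong property (T). Finally, for every Banach space, we compute the largest admissible growth rate of two-step representations, up to a factor that depends only on the group.
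\end{abstract}

\maketitle

\section{Introduction}

Kazhdan's property (T) says that certain averages over a group converge in norm, in every unitary representation, to the projection onto the invariant vectors. Lafforgue's strong property (T) \cite{Laf08} asks the same of representations whose norm may grow at a small exponential rate. It can be formulated for any class of Banach spaces, and a larger class gives stronger consequences for fixed points and for expanders. Since the regular representation on $L_1$ is an obstruction, the natural range is that of the spaces of nontrivial Rademacher type.

Over non-archimedean local fields this range was reached by Lafforgue \cite{Laf09} and Liao \cite{Liao}, and by de la Salle \cite{dlS} for non-cocompact lattices. Over the reals, the results of \cite{dlS15,dLdlS15,dLMdlS,dlS} need further assumptions on the spaces. Removing them is a question of Lafforgue \cite{Laf09}, and it is presented in \cite{dlS} as the main open problem in the area. For \emph{isometric} actions on \emph{uniformly convex} spaces, the corresponding fixed point conjecture of \cite{BFGM} was proved by Oppenheim \cite{Opp} and by de Laat and de la Salle \cite{dLdlS23}. Very recently Yao \cite{Yao} answered Lafforgue's question for $\SL_3(\R)$ and its lattices. Through \cite[Theorem 1.5]{dlS}, Yao's estimate also covers the simple Lie groups whose Lie algebra contains $\mathfrak{sl}_3(\R)$. It leaves out those with restricted root system $B_2$ or $BC_2$. Here we settle the question in all cases.

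We keep the terminology of \cite{dlS}, whose statements we quote with their arXiv numbering. A \emph{higher rank group} is a finite product of factors of two kinds: connected simple Lie groups of real rank $\geq 2$, with arbitrary center, and connected almost simple algebraic groups of split rank $\geq 2$ over local fields.

\begin{thm}\label{thm:T} Higher rank groups and their lattices have strong property (T) with respect to every class of Banach spaces of nontrivial type.
\end{thm}

Among the new cases are $\Sp_4(\R)$ and its universal cover, $\Sp_4(\C)$, the groups $\mathrm{SO}(2,n)$ for $n\geq 3$, the groups $\mathrm{SU}(2,n)$ and $\Sp(2,n)$ for $n\geq2$, and all their lattices. We prove the theorem in the stronger form that was introduced in \cite{dlS}.

\begin{defn} A \emph{two-step representation} of $G$ consists of Banach spaces $X_0,X_1,X_2$ and strongly continuous maps $\pi_i\colon G\to B(X_i,X_{i+1})$, $i=0,1$, such that $\pi_1(g)\pi_0(h)$ depends only on $gh$. This operator is written $\pi(gh)$.
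\end{defn}

Let $\ell$ be a length function on $G$ and let $\cE$ be a class of Banach spaces. The pair $(G,\ell)$ has $(*_\cE)$ \emph{with exponents} $s,t>0$ if there are a constant $C$ and probability measures $m_n$ supported in $\{\ell\leq n\}$ with the following property. For every two-step representation with $X_1\in\cE$ and $\|\pi_i(g)\|\leq Le^{s\ell(g)}$, there is $P\in B(X_0,X_2)$ such that
\begin{gather}
\|\pi(m_n)-P\|\leq CL^2e^{-tn},\label{eq:cauchy}\\
\lim_n\|\pi(\delta_gm_n\delta_{g'})-\pi(m_n)\|=0\quad\text{for all }g,g'\in G.\label{eq:inv}
\end{gather}
A compactly generated group has $(*_\cE)$ if this holds for a word-length and some exponents. It then holds for every length function, and it implies strong property (T) with respect to $\cE$ \cite[Lemma 2.6 and \S2.3]{dlS}. So Theorem \ref{thm:T} is contained in our main result.

\begin{thm}\label{thm:main} Higher rank groups and their lattices have $(*_\cE)$ for every class $\cE$ of nontrivial type.
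\end{thm}

Lafforgue's arguments \cite{Laf08,Laf09} then give the following.

\begin{cor}\label{cor:fixed} Let $X$ have nontrivial type. Every continuous affine isometric action on $X$ of a higher rank group, or of a lattice in one, has a fixed point. The Cayley graphs of finite quotients of such a lattice, with orders tending to infinity, do not embed equi-coarsely in $X$.
\end{cor}

\subsection*{General Lie groups}
The proof does not need semisimplicity, and it leads to a classification. When no class is mentioned, strong property (T) refers to Hilbert spaces.

\begin{thm}\label{thm:Lie} For a connected Lie group $G$ the following are equivalent.
\begin{enumerate}
\item[(i)] $G$ has $(*_\cE)$ for every class $\cE$ of nontrivial type.
\item[(ii)] $G$ has strong property (T).
\item[(iii)] $G$ has property (T), and no quotient of $G$ is a simple Lie group of real rank one.
\end{enumerate}
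If $\Gamma\subset G$ is a lattice, they are also equivalent to (i) for $\Gamma$, and to (ii) for $\Gamma$.
\end{thm}

In particular strong property (T) passes from a connected Lie group to all its lattices. Whether this holds in arbitrary locally compact groups is asked in \cite{dlS}, and we do not decide it.

\subsection*{The optimal growth rate}
For a nonzero Banach space $X$, let $\gamma_N(X)$ be the norm on $\ell_2^N(X)$ of the matrix $(\frac1Ne^{2\pi ijk/N})_{0\leq j,k<N}$, and put
\[\ep(X)=\lim_{k\to\infty}-\frac1k\log_2\gamma_{2^k}(X)\in[0,\tfrac12].\]
The limit exists by Lemma \ref{lem:fft}. It is positive exactly when $X$ has nontrivial type, and $\ep(L_p)=\min(\frac1p,1-\frac1p)$. Given a word-length $\ell$ on $G$, let $s(G,X)$ be the supremum of the first exponents $s$ with which $(G,\ell)$ has $(*_{\{\ell_2(X)\}})$. We set it equal to $0$ if there is no such $s$.

\begin{thm}\label{thm:rate} Let $G$ be a noncompact Lie group satisfying the conditions of Theorem \ref{thm:Lie}, or a lattice in such a group. There is $c>0$ such that, for every nonzero Banach space $X$,
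\[c\,\ep(X)\leq s(G,X)\leq c^{-1}\ep(X).\]
In particular $G$ has $(*_{\{\ell_2(X)\}})$ if and only if $X$ has nontrivial type.
\end{thm}

The upper bound is a statement about two-step representations. We do not claim it for genuine representations.

\subsection*{Outline of the proof}
The earlier proofs for Lie groups combine estimates on a maximal compact subgroup with a path in a Weyl chamber. For $\Sp_4(\R)$ they require an estimate on $\mathrm{SU}(2)$ \cite[(1.3)]{dlS}, which we bypass. We use unipotent subgroups instead, an idea that comes from \cite{Opp,dLdlS23}, though with different measures and a different argument.

Let $\varphi$ be a smoothed coefficient of a two-step representation, and let $a$ be a regular split element. The elements $g$ for which $\varphi(a^ng)-\varphi(a^n)$ is exponentially small, uniformly in $\varphi$, form a group. This group contains the negative root groups by Mautner's argument, as in \cite[Section 4]{Laf08} and \cite[Section 4]{dlS}. The new point is that it also contains the positive simple root groups, so that it is the whole group.

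The only analytic input for this is a H\"older estimate, Proposition \ref{prop:holder}. It rests on Lafforgue's fast Fourier transform argument \cite{Laf09}, which was carried over to the reals by Yao \cite{Yao}, and it is close to Yao's estimate for flat model operators. We give a short complete proof, because we need to know the exponent.

Section \ref{sec:simple} treats simple Lie groups and Section \ref{sec:general} treats the other Lie groups. Lattices are dealt with in Section \ref{sec:lattices}, and the upper bound of Theorem \ref{thm:rate} in Section \ref{sec:upper}. The non-archimedean factors and the induction to lattices are quoted from \cite{dlS}.

\section{Preliminaries}

\subsection{Notation}
Banach spaces are complex and the duality bracket is bilinear. We write $\e(\tau)=e^{2\pi i\tau}$. Groups are locally compact and compactly generated. We fix a compact symmetric generating set $Q$ containing the identity, with word-length $\ell$. Measures on $G$ have compact support. Convolution is written as a product, $\check\mu$ is the image of $\mu$ under inversion, and $\varphi(\mu)=\int\varphi\,d\mu$.

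\subsection{Type and the Fourier transform}
A class $\cE$ has \emph{nontrivial type} if its members have Rademacher type $p$ with constant $T$, for some common $p>1$ and $T<\infty$. Equivalently, they do not contain the spaces $\ell_1^N$ with uniformly bounded distortion.

For $0<\ep\leq\frac12$ and $K\geq1$, let $\cF(\ep,K)$ be the class of spaces $X$ such that $\gamma_N(X)\leq KN^{-\ep}$ whenever $N$ is a power of $2$. It contains the Hilbert spaces. It is stable under subspaces, ultraproducts and $X\mapsto L_2(\Omega;X)$. It is stable under duality because the Fourier matrix is symmetric, and it has nontrivial type because $\gamma_N(\ell_1^N)=1$. The converse is a consequence of Bourgain's Hausdorff--Young inequality.

\begin{thm}[\cite{Bou}, {\cite[Corollaire 2.2]{Laf09}}]\label{thm:bourgain} Every class of nontrivial type is contained in some $\cF(\ep,K)$.
\end{thm}

Until the end of Section \ref{sec:general}, constants called $C$ may depend on $\ep$ and $K$. Constants called $c$, $c_0$ or $R$ do not.

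\subsection{Coefficients}
Fix $\ep$ and $K$. For $s>0$, let $\cB_s=\cB_s(G)$ be the set of continuous functions $\varphi\colon G\to\C$ for which there are $X\in\cF(\ep,K)$ and maps $\xi\colon G\to X$, $\eta\colon G\to X^*$ with
\[\varphi(gh)=\langle\eta(g),\xi(h)\rangle,\qquad\|\xi(g)\|\leq e^{s\ell(g)},\qquad\|\eta(g)\|\leq e^{s\ell(g)}.\]
No regularity is required of $\xi$ and $\eta$.

\begin{lemma}\label{lem:B} Let $\varphi\in\cB_s$. Then $|\varphi|\leq e^{s\ell}$, and $g\mapsto\varphi(g^{-1})$ belongs to $\cB_s$. If $\nu,\nu'$ are probability measures on $Q^k,Q^{k'}$, then $g\mapsto\varphi(\nu\delta_g\nu')$ belongs to $e^{s(k+k')}\cB_s$.
\end{lemma}
\begin{proof} The first claim is clear. For the second, exchange $\xi$ and $\eta$ and replace $X$ by $X^*$. For finitely supported measures, the third follows by averaging translates of $\eta$ and $\xi$. In general the function is continuous and is a pointwise limit of functions of this kind, so it factors through an ultraproduct.
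\end{proof}

Put $\|\mu\|_s=\sup_{\varphi\in\cB_s}|\varphi(\mu)|$. This seminorm increases with $s$, and for $\nu,\nu'$ as in the lemma,
\begin{equation}\label{eq:norm}\|\check\mu\|_s=\|\mu\|_s,\qquad\|\nu\mu\nu'\|_s\leq e^{s(k+k')}\|\mu\|_s.\end{equation}
Consider a two-step representation with $X_1\in\cF(\ep,K)$ and $\|\pi_i(g)\|\leq Le^{s\ell(g)}$. For unit vectors $x\in X_0$ and $y\in X_2^*$, the function $L^{-2}\langle y,\pi(\cdot)x\rangle$ lies in $\cB_s$. Hence $\|\pi(\mu)\|\leq L^2\|\mu\|_s$.

\begin{defn} We say that $G$ has property (U) if there are $c>0$ and probability measures $m_n$ on $Q^n$ such that, for all $\ep$ and $K$, and for $s=c\ep$,
\[\|m_{n+1}-m_n\|_s\leq Ce^{-sn}\quad\text{and}\quad\lim_n\|\delta_gm_n\delta_{g'}-m_n\|_s=0\ \text{ for all }g,g'\in G.\]
\end{defn}

Thus (U) implies $(*_{\cF(\ep,K)})$ with exponents $s=t=c\ep$, and with measures that do not depend on the class.

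\subsection{Two basic lemmas}
The first one reduces (U) to a one-sided invariance under generators.

\begin{lemma}\label{lem:criterion} Let $c_0>0$, let $R\geq 1$ be an integer, and let $\mu_n$, $n\geq1$, be probability measures on $Q^{Rn}$. Suppose that for all $\ep$ and $K$, and for $t=c_0\ep$,
\[\|\mu_n\delta_g-\mu_n\|_t\leq Ce^{-tn}\qquad(g\in Q,\ n\geq1).\]
Then $G$ has (U).
\end{lemma}
\begin{proof} Put $s=t/(4R)$. Telescoping along a word and using \eqref{eq:norm}, we get
\begin{equation}\label{eq:telescope}\|\mu_n\delta_g-\mu_n\|_s\leq Cke^{sk-tn}\qquad(g\in Q^k).\end{equation}
Let $|n-n'|\leq1$. Integrating against $\check\mu_{n'}$ gives $\|\mu_n\check\mu_{n'}-\mu_n\|_s\leq Ce^{-tn/2}$. If we exchange $n$ and $n'$ and apply the inversion, we obtain the same bound for $\mu_n\check\mu_{n'}-\check\mu_{n'}$. Therefore $\|\mu_n-\check\mu_{n'}\|_s\leq Ce^{-tn/2}$, and so $\|\mu_{n+1}-\mu_n\|_s\leq Ce^{-tn/2}$.

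By \eqref{eq:telescope}, $\mu_n$ is asymptotically right invariant and $\check\mu_n$ is asymptotically left invariant. Since $\|\mu_n-\check\mu_n\|_s\to0$, the sequence $\mu_n$ is both. Take $m_n=\mu_{\lfloor n/R\rfloor}$, with $\mu_0$ the Dirac mass at the identity.
\end{proof}

\begin{lemma}\label{lem:extension} Let $j\colon G'\to G$ be a continuous homomorphism such that $\overline{j(G')}$ is normal and cocompact. If $G'$ has (U), then so does $G$.
\end{lemma}
\begin{proof} Let $\nu$ be a compactly supported probability measure on $G$ that projects to the Haar measure of the compact group $\bar G=G/\overline{j(G')}$. Choose $R$ so that $Q^R$ contains the support of $\nu$ and the image of the generating set of $G'$. Let $m_n$ and $s=c\ep$ be given by (U) for $G'$.

Let $\varphi\in\cB_{s/R}(G)$. The function $h\mapsto\varphi(gj(h)g')$ belongs to $e^{s(\ell(g)+\ell(g'))}\cB_s(G')$. So its integral against $m_n$ converges to a limit $\Psi(g,g')$, with error at most $Ce^{s(\ell(g)+\ell(g')-n)}$. The function $\Psi$ is therefore continuous. It satisfies $\Psi(gj(h),j(h')g')=\Psi(g,g')$, so it descends to $\bar G\times\bar G$.

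Put $\mu_n=\nu\,j_*(m_n)\,\nu$. For $g\in Q$, both $\varphi(\mu_n\delta_g)$ and $\varphi(\mu_n)$ are within $Ce^{-sn}$ of the Haar integral of $\Psi$. Now apply Lemma \ref{lem:criterion} with $t=s/R$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} for simple Lie groups}\label{sec:simple}

We prove slightly more than the title of this section says. Let $G$ be a connected Lie group. Suppose that its Lie algebra $\g$ contains a subalgebra $\h$ that is a direct sum of copies of $\mathfrak{sl}_3(\R)$ and $\mathfrak{sp}_4(\R)$. Fix a split Cartan subalgebra of $\h$ and a basis of simple roots. Let $H$ be the element on which all simple roots take the value $1$, and put $\g_\lambda=\{x\in\g:[H,x]=\lambda x\}$.

The element $2H$ is the neutral element of an $\mathfrak{sl}_2$-triple in $\h$. Hence $\g=\bigoplus_{\lambda\in\frac12\Z}\g_\lambda$, and $\g_\lambda$ lies in the $\h$-module generated by $\g_{-\lambda}$. The subalgebra $\g'$ generated by the $\g_\lambda$ with $\lambda\neq0$ is normalized by $\g_0$. So it is an ideal of $\g$, and it contains $\h$.

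\begin{thm}\label{thm:core} If $\g'=\g$, then $G$ has (U).
\end{thm}

A simple real Lie algebra of real rank $\geq2$ contains $\mathfrak{sl}_3(\R)$ or $\mathfrak{sp}_4(\R)$ \cite[Proposition I.1.6.2]{Mar}. So the theorem applies to every connected simple Lie group of real rank $\geq2$, whatever its center.

\subsection{A H\"older estimate}
Let $E$ be a Banach space, and let $B\in B(E)$ be such that $\e(\tau B)$ is an isometry for all $\tau\in\R$. Denote by $\gamma_N(B)$ the norm on $\ell_2^N(E)$ of the matrix $(\frac1N\e(jkB/N))_{0\leq j,k<N}$. For $B=1$ this is $\gamma_N(E)$.

\begin{lemma}\label{lem:fft} For all $M,N\geq1$,
\[\gamma_{MN}(B)\leq e^{2\pi\|B\|}\gamma_M(B)\gamma_N(B)\quad\text{and}\quad\gamma_M(B)\leq e^{2\pi M\|B-1\|}\gamma_M(E).\]
\end{lemma}
\begin{proof} Let $(T_{jk})$ be a matrix with entries in $B(E)$, let $D\in B(E)$, and let $a_j,b_k\in[-1,1]$. Expanding the exponential shows that
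\begin{equation}\label{eq:schur}\|(\e(a_jb_kD)T_{jk})\|\leq e^{2\pi\|D\|}\|(T_{jk})\|.\end{equation}
The choice $a_j=j/M$, $b_k=k/M$, $D=M(B-1)$ gives the second inequality.

For the first, write $j=j_0+Mj_1$ and $k=k_0+Nk_1$, with $0\leq j_0,k_1<M$ and $0\leq j_1,k_0<N$. Then
\[\frac{jk}{MN}=\frac{j_0}{M}\frac{k_0}{N}+\frac{j_0k_1}{M}+j_1k_1+\frac{j_1k_0}{N}.\]
By \eqref{eq:schur}, dropping the first term costs a factor $e^{2\pi\|B\|}$. The remaining matrix is a composition of three operators. The first acts in the variable $k_0$ by $(\frac1N\e(j_1k_0B/N))$, with $k_1$ fixed. The second is the diagonal isometry $\e(j_1k_1B)$. The third acts in the variable $k_1$ by $(\frac1M\e(j_0k_1B/M))$, with $j_1$ fixed. Their norms are $\gamma_N(B)$, $1$ and $\gamma_M(B)$.
\end{proof}

In particular $k\mapsto\log(e^{2\pi}\gamma_{2^k}(X))$ is subadditive. So the limit defining $\ep(X)$ exists, and
\begin{equation}\label{eq:fekete}\gamma_N(X)\geq e^{-2\pi}N^{-\ep(X)}\quad\text{for every power $N$ of $2$.}\end{equation}

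\begin{prop}\label{prop:holder} Let $X\in\cF(\ep,K)$ and let $\Phi\colon\R\to\C$ be continuous. Let $\xi\colon[0,1]\times[-2,2]\to X$ and $\eta\colon[0,1]^2\to X^*$ be maps with $\sup\|\xi\|\sup\|\eta\|\leq\Lambda$ and
\[|\langle\eta(v,r),\xi(u,r')\rangle-\Phi(r+r'-uv)|\leq\kappa\]
for all values of the variables. Then
\[|\Phi(\tau)-\Phi(0)|\leq C\Lambda|\tau|^{\ep/2}+2\kappa\qquad(|\tau|\leq1),\]
where $C$ depends only on $\ep$ and $K$.
\end{prop}
\begin{proof} By homogeneity we may assume that $\|\xi\|,\|\eta\|\leq1$ and $\Lambda=1$. Since $\Phi$ is locally uniformly continuous, we may also assume that $\xi$ and $\eta$ are constant on the cells of a fine grid. This increases $\kappa$ by an arbitrarily small amount.

Let $E=L_2(\R;X)$, with translations $(V_\sigma f)(r)=f(r+\sigma)$. Define $f_u\in E$ and $g_v\in E^*$ by
\[f_u=1_{[-2,2]}\,\xi(u,\cdot),\qquad\langle g_v,f\rangle=\int_0^1\langle\eta(v,r),f(-r)\rangle\,dr.\]
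They have norms at most $2$ and $1$. We set them equal to $0$ when $u$ or $v$ is outside $[0,1]$. For $T\in B(E)$ put
\[I(T)=\iint\langle g_v,V_{uv}Tf_u\rangle\,du\,dv,\]
so that $|I(T)|\leq2\|T\|$. The hypothesis gives $|I(V_\tau)-\Phi(\tau)|\leq\kappa$ for $|\tau|\leq1$. It is therefore enough to show that $|I(V_\tau-1)|\leq C|\tau|^{\ep/2}$.

For $\psi\in C_c^\infty(\R)$, write $\psi(\zeta)=\int\hat\psi(\sigma)\e(\sigma\zeta)\,d\sigma$ and put $T_\psi=\int\hat\psi(\sigma)V_\sigma\,d\sigma$. The map $\psi\mapsto T_\psi$ is multiplicative. We have $\|T_\psi\|\leq\|\hat\psi\|_1$, and this bound does not change under an affine change of the variable $\zeta$. Moreover
\begin{equation}\label{eq:mult}V_\sigma T_\psi=T_{\e(\sigma\zeta)\psi},\qquad\frac{d}{d\sigma}V_\sigma T_\psi=2\pi iV_\sigma T_{\zeta\psi}.\end{equation}
Fix $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put $\chi_1(\zeta)=\zeta\chi(\zeta)$. Fix a power $M\geq2$ of $2$ with $e^{6\pi}KM^{-\ep/2}\leq1$, and put $\theta=(M\|\hat\chi_1\|_1)^{-1}$.

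We claim that if $|\omega|\geq1$ and $\psi$ is supported in $\{\zeta:|\zeta/\omega-1|\leq\theta\}$, then
\begin{equation}\label{eq:piece}|I(T_\psi)|\leq C|\omega|^{-\ep/2}\|T_\psi\|.\end{equation}
Let $E_\psi$ be the closure of the range of $T_\psi$. It is translation invariant and belongs to $\cF(\ep,K)$. Let $B$ be the restriction to $E_\psi$ of $1+\theta T_{\psi_1}$, where $\psi_1(\zeta)=\chi_1((\zeta/\omega-1)/\theta)$. Then $\|B-1\|\leq1/M$. On the support of $\psi$ we have $1+\theta\psi_1=\zeta/\omega$. So \eqref{eq:mult} shows that $V_\sigma=\e(\sigma\omega B)$ on $E_\psi$. By Lemma \ref{lem:fft} and induction on $n$,
\[\gamma_{M^n}(B)\leq(e^{6\pi}KM^{-\ep})^n\leq M^{-n\ep/2}.\]
Choose $N=M^n$ with $N\leq|\omega|<MN$. In the integral defining $I(T_\psi)$, replace $(u,v)$ by $(u+k/\omega,v+j/N)$ and average over $0\leq j,k<N$. This gives
\[I(T_\psi)=\iint\frac1{N^2}\sum_{j,k}\big\langle g_{v+j/N},\,V_{u(v+j/N)}\,\e(jkB/N)\,V_{vk/\omega}T_\psi f_{u+k/\omega}\big\rangle\,du\,dv.\]
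The integrand vanishes outside a set of area at most $4$. The translation to the left of $\e(jkB/N)$ does not depend on $k$, and the one to its right does not depend on $j$. So the integrand is bounded by $2\gamma_N(B)\|T_\psi\|$, and \eqref{eq:piece} follows.

Finally, write $\chi(\zeta/2)-\chi(\zeta)$ as a finite sum of smooth functions $\psi^{(i)}$, supported in intervals $\{|\zeta/\omega_i-1|\leq\theta\}$ with $1\leq|\omega_i|\leq4$. Put $\psi_{i,l}(\zeta)=\psi^{(i)}(2^{-l}\zeta)$. The operators $T_{\chi(2^{-l}\cdot)}$ are uniformly bounded and tend strongly to the identity. Hence
\[I(V_\tau-1)=I((V_\tau-1)T_\chi)+\sum_{l\geq0}\sum_iI((V_\tau-1)T_{\psi_{i,l}}).\]
By \eqref{eq:mult}, $\|(V_\tau-1)T_\chi\|\leq C|\tau|$ and $\|(V_\tau-1)T_{\psi_{i,l}}\|\leq C\min(1,2^l|\tau|)$. Apply \eqref{eq:piece} to $(\e(\tau\zeta)-1)\psi_{i,l}$, with $\omega=2^l\omega_i$. We obtain
\[|I(V_\tau-1)|\leq C|\tau|+C\sum_{l\geq0}2^{-l\ep/2}\min(1,2^l|\tau|)\leq C|\tau|^{\ep/2}.\qedhere\]
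\end{proof}

\subsection{Invariance under the simple root groups}
Put $a=\exp H$ and fix a norm $|\cdot|$ on $\g$. Let $\cL_s$ be the set of $\varphi\in\cB_s$ such that, for $g\in G$ and $|x|\leq1$,
\begin{equation}\label{eq:lip}|\varphi(\exp(x)g)-\varphi(g)|\leq|x|e^{s\ell(g)},\qquad|\varphi(g\exp x)-\varphi(g)|\leq|x|e^{s\ell(g)}.\end{equation}
By subdivision, these inequalities hold up to a constant for $x$ in any bounded set. It follows that $\varphi(\cdot\,q)\in C\cL_s$, uniformly for $\varphi\in\cL_s$ and for $q$ in a compact set.

The next lemma is the only place where the higher rank is used.

\begin{lemma}\label{lem:root} Let $z$ be a root vector for a simple root of $\h$. There is $R$ such that, for $0<s\leq1$, $\varphi\in\cL_s$, $n\geq1$ and $|\tau|\leq1$,
\[|\varphi(a^n\exp(\tau z))-\varphi(a^n)|\leq Ce^{(Rs-\ep/8)n}.\]
\end{lemma}
\begin{proof} Let $\alpha$ be the root of $z$, and let $\beta$ be the other simple root of the same simple factor of $\h$. Since $\alpha+\beta$ is a root, there are root vectors $x\in\h_{-\beta}$ and $y\in\h_{\alpha+\beta}$ with $[x,y]=z$. Put $w=[y,z]\in\h_{2\alpha+\beta}$, which may be zero.

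In types $A_2$ and $B_2$, none of $\alpha-\beta$, $2\alpha$, $3\alpha+\beta$, $3\alpha+2\beta$ is a root, whichever of $\alpha,\beta$ is the longer. So $x,z,w$ commute pairwise and $[y,w]=0$. Therefore
\[\Ad(\exp vy)x=x-vz-\tfrac{v^2}2w,\qquad\Ad(\exp vy)z=z+vw,\]
and the following identity holds in $G$ for all real $u,v,\rho$:
\begin{equation}\label{eq:comm}
\begin{split}&\exp(vy)\exp(\rho z)\exp(ux)\\&\qquad=\exp(ux)\exp((\rho-uv)z)\exp((\rho v-\tfrac{uv^2}2)w)\exp(vy).\end{split}
\end{equation}

Put $\Delta=e^{n/4}$. For $u,v,r\in[0,1]$ and $r'\in[-2,2]$, define
\[g(v,r)=a^n\exp(\Delta^{-2}vy)\exp(\Delta rz),\qquad h(u,r')=\exp(\Delta r'z)\exp(\Delta^3ux).\]
We have $\Ad(a)x=e^{-1}x$ and $\Ad(a)z=e\,z$. So \eqref{eq:comm} gives
\[g(v,r)h(u,r')=\exp(\Delta^{-1}ux)\cdot a^n\exp(\Delta(r+r'-uv)z)\cdot\exp(\Delta^{-1}bw)\exp(\Delta^{-2}vy),\]
where $b=(r+r')v-uv^2/2$ satisfies $|b|\leq4$.

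Conjugation by powers of $a$ shows that $\exp(\sigma x)$ and $\exp(\sigma z)$ have length $O(\log(2+|\sigma|))$. So all the group elements above have length $O(n)$. Put $\Phi(\sigma)=\varphi(a^n\exp(\Delta\sigma z))$. Three applications of \eqref{eq:lip} give, for a suitable $R$,
\[|\varphi(g(v,r)h(u,r'))-\Phi(r+r'-uv)|\leq Ce^{Rsn}\Delta^{-1}.\]
On the other hand $\varphi(g(v,r)h(u,r'))=\langle\eta(g(v,r)),\xi(h(u,r'))\rangle$, where $\xi,\eta$ come from the definition of $\cB_s$. We may thus apply Proposition \ref{prop:holder} with $\Lambda=e^{Rsn}$, after increasing $R$ if necessary. At the point $\tau/\Delta$ it yields
\[|\varphi(a^n\exp(\tau z))-\varphi(a^n)|\leq Ce^{Rsn}(\Delta^{-\ep/2}+\Delta^{-1}).\qedhere\]
\end{proof}

Choose one root vector for each simple root of $\h$, and let $R\geq\max(1,\ell(a))$ be valid in Lemma \ref{lem:root} for all of them. From now on $s=\ep/(64R)$.

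\begin{lemma}\label{lem:good} Assume that $\g'=\g$. For every compact $Y\subset G$ there is $C$ such that
\[|\varphi(a^ng)-\varphi(a^n)|\leq Ce^{-\ep n/16}\qquad(\varphi\in\cL_s,\ g\in Y,\ n\geq1).\]
\end{lemma}
\begin{proof} Call a compact set \emph{good} if it satisfies the conclusion. Finite unions of good sets are good. So are products, because
\[\varphi(a^ngg')-\varphi(a^n)=\big(\varphi'(a^ng)-\varphi'(a^n)\big)+\big(\varphi(a^ng')-\varphi(a^n)\big),\]
with $\varphi'=\varphi(\cdot\,g')\in C\cL_s$.

Let $\Sigma\subset\g$ consist of the chosen simple root vectors, together with a basis of each $\g_\lambda$ with $\lambda<0$. For $x\in\Sigma$, the set $\exp([-1,1]x)$ is good. For the simple root vectors this is Lemma \ref{lem:root}. For $x\in\g_\lambda$ with $\lambda<0$ it follows from \eqref{eq:lip}, since $a^n\exp(\tau x)=\exp(e^{\lambda n}\tau x)a^n$ and $\lambda\leq-\frac12$.

The Lie algebra generated by $\Sigma$ contains the root vectors of all simple roots and of their negatives, so it contains $\h$. It then contains every $\g_\lambda$ with $\lambda\neq0$, and hence equals $\g$. Consequently the compact symmetric good set $Y_0=\bigcup_{x\in\Sigma}\exp([-1,1]x)$ generates $G$. By Baire's theorem, every compact subset of $G$ lies in a power of $Y_0$.
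\end{proof}

\subsection{End of proof of Theorem \ref{thm:core}}
Take a smooth probability density on $\g$, supported in a small ball on which $\exp$ is a diffeomorphism. For $0<r\leq1$, dilate it by $r$, and let $\nu_r$ be the image of the resulting measure under $\exp$. Put $d=\dim G$. The density of $\nu_r$ has first derivatives $O(r^{-d-1})$ and a support of volume $O(r^d)$. So, in total variation,
\begin{equation}\label{eq:TV}\|\delta_{\exp x}\nu_r-\nu_r\|_{TV}+\|\nu_r\delta_{\exp x}-\nu_r\|_{TV}\leq C|x|/r\qquad(x\in\g).\end{equation}
Put $\nu=\nu_1$. We check the hypothesis of Lemma \ref{lem:criterion} for
\[\mu_n=\nu\,\delta_{a^n}\,\nu.\]

Let $\varphi\in\cB_s$, $g\in Q$ and $r=e^{-\ep n/32}$. By Lemma \ref{lem:B} and \eqref{eq:TV}, the function $\varphi_r(h)=\varphi(\nu\delta_h\nu_r)$ belongs to $Cr^{-1}\cL_s$. Since $\delta_g\delta_{\exp x}=\delta_{\exp(\Ad(g)x)}\delta_g$, the estimate \eqref{eq:TV} for $\nu$ also gives $\|\nu\delta_g\nu_r-\nu\delta_g\|_{TV}\leq Cr$. Using this and then Lemma \ref{lem:good}, we find
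\begin{align*}
\varphi(\mu_n\delta_g)&=\int\varphi_r(a^nhg)\,d\nu(h)+O(re^{Rsn})\\
&=\varphi_r(a^n)+O(r^{-1}e^{-\ep n/16}+re^{Rsn})=\varphi_r(a^n)+O(e^{-\ep n/64}).
\end{align*}
The main term does not depend on $g$, and $Q$ contains the identity. Hence $\|\mu_n\delta_g-\mu_n\|_s\leq Ce^{-sn}$ for $g\in Q$. Lemma \ref{lem:criterion} applies, and Theorem \ref{thm:core} is proved.

\section{Extension to other Lie groups}\label{sec:general}

\begin{prop}\label{prop:LieU} A connected Lie group satisfying condition (iii) of Theorem \ref{thm:Lie} has (U).
\end{prop}
\begin{proof} Let $\mathfrak s_1,\dots,\mathfrak s_k$ be the noncompact simple ideals of a Levi subalgebra of $\g$. Each is the Lie algebra of a quotient of $G$, so it has real rank $\geq2$. Choose a copy $\h_i\subset\mathfrak s_i$ of $\mathfrak{sl}_3(\R)$ or $\mathfrak{sp}_4(\R)$, and define $\g'$ from $\h=\bigoplus\h_i$ as in Section \ref{sec:simple}. This ideal contains $\h$, hence every $\mathfrak s_i$.

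Let $G'$ be the analytic subgroup with Lie algebra $\g'$, equipped with its own Lie group topology. It has (U) by Theorem \ref{thm:core}. The group $G/\overline{G'}$ is compact modulo its radical, so it is amenable. It also has property (T), so it is compact. We conclude by Lemma \ref{lem:extension}.
\end{proof}

We can now prove the equivalence of (i), (ii) and (iii) in Theorem \ref{thm:Lie}. Proposition \ref{prop:LieU} and Theorem \ref{thm:bourgain} show that (iii) implies (i). Taking for $\cE$ the Hilbert spaces shows that (i) implies (ii).

That (ii) implies (iii) is known. Strong property (T) implies property (T), and it passes to quotients. By \cite[Sections 1 and 4]{Laf08}, it passes to cocompact lattices and fails for infinite hyperbolic groups. A center-free simple Lie group of real rank one has a cocompact lattice \cite{Bor}, and such a lattice is infinite and hyperbolic.

\section{From groups to lattices}\label{sec:lattices}

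\subsection{Known results on lattices}
A lattice $\Gamma\subset G$ is \emph{undistorted} if it is finitely generated and its word-length satisfies $\ell_\Gamma\leq C\ell$ on $\Gamma$. Lattices in higher rank groups are undistorted, by Lubotzky, Mozes and Raghunathan \cite{LMR}; see \cite[Theorem 5.1]{dlS} for groups with infinite center.

\begin{thm}[de la Salle]\label{thm:induction} Let $\Gamma\subset G$ be an undistorted lattice. There is $c>0$, depending only on the two groups and their word-lengths, with the following property. If $G$ has $(*_{\cF(\ep,K)})$ with exponents $s,t$, then $\Gamma$ has it with exponents $c\min(s,1)$ and $c\min(t,1)$.
\end{thm}

This is \cite[Theorem 5.4 and Remark 5.5]{dlS}, followed by the change of length function of \cite[Lemma 2.6]{dlS}. The proof there gives, for $(\Gamma,\ell|_\Gamma)$, the exponents $\min(s_0/4,s/2)$ and $\min(s_0/20,t/5)$. Here $s_0>0$ is chosen so that $e^{s_0\ell}$ is integrable on a fundamental domain, so it does not depend on the class. We need these values only for Theorem \ref{thm:rate}.

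\subsection{Distortion in general Lie groups}

\begin{prop}\label{prop:undistorted} Let $G$ be a connected Lie group with no simple quotient of real rank one. Then every lattice $\Gamma\subset G$ is undistorted.
\end{prop}
\begin{proof} The statement for $\Gamma$ follows from the statement for its preimage in the universal cover, so we assume that $G$ is simply connected. Then $G=A\rtimes S$, where $A$ is connected and amenable, and $S$ is a higher rank group or is trivial.

The projection $\Lambda$ of $\Gamma$ to $S$ is a lattice, and $\Gamma\cap A$ is a lattice in $A$ \cite[Lemma 2.1]{GS}. The latter is cocompact, as is every lattice in a connected amenable Lie group \cite{BCGM}. So $\Gamma$ is cocompact in the compactly generated group $G_0=A\rtimes\Lambda$. It suffices to show that a word-length $\ell_0$ of $G_0$ satisfies $\ell_0\leq C\ell$.

Let $\mathfrak a,\mathfrak s$ be the Lie algebras of $A,S$, and put $W=[\mathfrak s,\mathfrak a]$. Then $\mathfrak a=\mathfrak a^{\mathfrak s}\oplus W$, and both $\mathfrak s$ and the centralizer $\mathfrak a^{\mathfrak s}$ normalize $W$. So the subalgebra $\mathfrak u$ generated by $W$ is an ideal of $\g$. It is nilpotent, because $W\subset[\g,\operatorname{rad}\g]$. The corresponding normal subgroup $U\subset A$ is closed and simply connected, and the images of $A$ and $S$ in $G/U$ commute. Let $\ell_U$ be a word-length on $U$. We claim that
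\begin{equation}\label{eq:logU}\ell_0(u)\leq C\log(2+\ell_U(u))\qquad(u\in U).\end{equation}

Call $v\in W$ \emph{contracted} if $\Ad(\lambda)^kv\to0$ as $k\to\infty$, for some $\lambda\in\Lambda$. We first show that such vectors span $W$. Their span is $\Lambda$-invariant. By Borel's density theorem \cite[Chapter V]{Rag} it is $S$-invariant, so it has an $S$-invariant complement $W'$. On $W'$ all eigenvalues of elements of $\Lambda$ have modulus $1$, so their traces are bounded. By Borel's theorem again, $W'$ is a semisimple $\Lambda$-module. So the trace form is nondegenerate on the algebra spanned by the image of $\Lambda$, and this image is bounded. Thus $\Lambda$ preserves a scalar product on $W'$, and so does $S$. Having no compact factor, $S$ acts trivially on $W'$, which forces $W'=0$.

If $v$ is contracted, the convergence is exponential. The identity $\exp(\tau v)=\lambda^{-k}\exp(\tau\Ad(\lambda)^kv)\lambda^k$ then gives $\ell_0(\exp\tau v)=O(\log(2+|\tau|))$.

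Choose a basis $v_1,\dots,v_d$ of $\mathfrak u$ adapted to the lower central series, in which the vectors of the $j$-th layer are $j$-fold brackets of contracted vectors. Let $c_i(\tau)$ be the iterated group commutator of exponentials that corresponds to $v_i$, with its first entry $\exp v$ replaced by $\exp(\tau v)$. Then $\ell_0(c_i(\tau))=O(\log(2+|\tau|))$. Also $\log c_i(\tau)$ is a polynomial in $\tau$, equal to $\tau v_i$ modulo the next term of the series. So the polynomial map $(\tau_i)\mapsto\log(c_1(\tau_1)\cdots c_d(\tau_d))$ is unitriangular, and has a polynomial inverse. Since $|\log u|$ is at most polynomial in $\ell_U(u)$, this proves \eqref{eq:logU}.

Now let $g\in G_0$ with $\ell(g)=n\geq1$. We may assume that $Q$ is the union of compact generating sets of $A$ and of $S$. Then $g=b_1\sigma_1\cdots b_n\sigma_n$ with $b_i\in Q\cap A$ and $\sigma_i\in Q\cap S$. Moving the $\sigma_i$ to the right gives
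\[g=u\cdot b_1\cdots b_n\cdot\sigma_1\cdots\sigma_n.\]
Here $u$ is a product of at most $n^2$ commutators $[\sigma_i,b_j]$, each conjugated by an element of $Q^{2n}$. These commutators lie in a fixed compact subset of $U$, and conjugation by an element of $Q$ multiplies $\ell_U$ by at most a constant. So $\ell_U(u)\leq n^2C^n$, and $\ell_0(u)=O(n)$ by \eqref{eq:logU}. Clearly $\ell_0(b_1\cdots b_n)=O(n)$. Finally $\sigma_1\cdots\sigma_n$ belongs to $\Lambda$, which is undistorted in $S$, so its $\ell_0$-length is also $O(n)$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}] By Theorem \ref{thm:bourgain} we may take $\cE=\cF(\ep,K)$. An archimedean factor of $G$ has (U) by Theorem \ref{thm:core}, together with Lemma \ref{lem:extension} if it is an algebraic group with several connected components. A non-archimedean factor has $(*_\cE)$ by \cite[Theorem 1.4]{dlS}, which says this for every class of nontrivial type. Property $(*_\cE)$ is stable under direct products \cite[Lemma 2.8]{dlS}, so $G$ has it. Theorem \ref{thm:induction} gives it for the lattices.
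\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}] We may complexify $X$. An affine isometric action gives a linear representation on $X\oplus\C$ that has linear growth and preserves the last coordinate. The vector $P(0,1)$ is invariant and has last coordinate $1$, so it yields a fixed point.

For a finite quotient $\Gamma_i$ of the lattice, consider the regular representation on $\ell_2(\Gamma_i;X)$. There $P$ is the mean, and $\|\pi(m_n)-P\|\leq\frac12$ for some $n$ that does not depend on $i$. So $\|f-Pf\|\leq2n\max_{g\in Q}\|f-\pi(g)f\|$ for all $f$. This Poincar\'e inequality rules out equi-coarse embeddings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lie}] Only the assertion on lattices remains. If $G$ satisfies (iii), then $\Gamma$ satisfies (i), by Propositions \ref{prop:LieU} and \ref{prop:undistorted} and Theorem \ref{thm:induction}. It then satisfies (ii). Conversely, a locally compact group has strong property (T) as soon as one of its lattices has it \cite[Corollary 5.9]{dlS}.
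\end{proof}

The same three results give the lower bound in Theorem \ref{thm:rate}. Indeed, if $0<\ep<\ep(X)$, then $\ell_2(X)\in\cF(\ep,K)$ for some $K$. We obtain the exponent $s=c\ep$, with $c$ independent of $\ep$ and $K$.

\section{Optimality of the growth rate}\label{sec:upper}

Fix a nonzero Banach space $X$ and put $Y=\ell_2(X)$. We identify $\ell_2(Y)$ with $Y$. The obstruction comes from the Fourier kernel of $\R^D$.

\begin{lemma}\label{lem:kernel} Let $D\geq1$ and $\theta>(2D+2)\ep(X)$. There are norm-continuous maps $\xi\colon\R^D\to Y$ and $\eta\colon\R^D\to Y^*$, and a constant $C$, such that
\[\langle\eta(u),\xi(v)\rangle=\e(u\cdot v),\qquad\|\xi(v)\|\leq C(1+|v|)^\theta,\qquad\|\eta(u)\|\leq C(1+|u|)^\theta.\]
\end{lemma}
\begin{proof} Say that a kernel has \emph{cost} at most $\kappa$ if it can be written $\langle\eta(\cdot),\xi(\cdot)\rangle$, with continuous maps into $Y^*$ and $Y$ such that $\sup\|\eta\|\sup\|\xi\|\leq\kappa$.

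\emph{Step 1: finite Fourier matrices.} Let $N$ be a power of $2$, and give $\Z/N$ its uniform probability. Choose unit vectors $f\in L_2(\Z/N;X)$ and $f^*\in L_2(\Z/N;X^*)$ such that
\[\gamma:=\mathbb E_{a,b}\,\e(ab/N)\langle f^*(a),f(b)\rangle\geq\tfrac12\gamma_N(X).\]
The substitution $(a,b)\to(a+j,b-k)$ gives
\[\gamma\,\e(jk/N)=\mathbb E_{a,b}\big\langle\e((a+j)b/N)f^*(a+j),\ \e(-ak/N)f(b-k)\big\rangle.\]
By \eqref{eq:fekete}, the kernel $\e(jk/N)$ on $\Z\times\Z$ has cost at most $CN^{\ep(X)}$.

\emph{Step 2: cubes.} Let $T$ be a power of $2$, and put $M=T^2$ and $N=M^{D+1}$. Consider the pairs $(u,p)\in[-T,T]^D\times\Z^D$ with $|Tu-p|_\infty\leq1$. They satisfy $|p|_\infty\leq2M$. Put
\[j(p)=\sum_{i=1}^Dp_iM^i,\qquad k(q)=\sum_{l=1}^Dq_lM^{D-l}.\]
Then $j(p)k(q)/N=\sum_{i,l}p_iq_lM^{i-l-1}$, and the terms with $i>l$ are integers. So for two such pairs $(u,p)$ and $(v,q)$ we have, modulo $1$,
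\[u\cdot v\equiv\frac{j(p)k(q)}N+(Tu-p)\cdot\frac vT+\frac pM\cdot(Tv-q)-\sum_{i<l}M^{i-l+1}\frac{p_i}M\frac{q_l}M.\]
Apart from the first term, the right side is a sum of at most $D^2+2D$ products $a(u,p)b(v,q)$ of continuous functions bounded by $2$.

Multiplying a kernel by $\e(ab)$ multiplies its cost by at most $e^{8\pi}$. Indeed, with $c_m=(2\pi)^m/m!$, it suffices to replace $\eta$ and $\xi$ by $(i^mc_m^{1/2}a^m\eta)_{m\geq0}$ and $(c_m^{1/2}b^m\xi)_{m\geq0}$. So $\e(u\cdot v)$, as a kernel on such pairs, has cost at most $CT^{\theta_0}$, where $\theta_0=(2D+2)\ep(X)$.

Let $\vartheta\geq0$ be a continuous function on $\R^D$, supported in $[-1,1]^D$, whose integer translates sum to $1$. Replace $\xi$ by $v\mapsto\sum_q\vartheta(Tv-q)\xi(v,q)$, and do the same with $\eta$. This shows that $\e(u\cdot v)$ has cost at most $CT^{\theta_0}$ on $[-T,T]^D\times[-T,T]^D$.

\emph{Step 3: gluing.} For $m\geq0$, let $\xi_m,\eta_m$ be the maps of Step 2 for $T=2^m$, normalized so that both are bounded by $C2^{m\theta_0/2}$. Let $\chi_m\colon\R^D\to[0,1]$ be continuous, supported in $[-2^m,2^m]^D$, and equal to $1$ on $[-2^{m-1},2^{m-1}]^D$. Put $\chi_{-1}=0$ and $\psi_m=\chi_m-\chi_{m-1}$. By telescoping,
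\[\sum_{m\geq0}\big(\psi_m(u)\chi_m(v)+\chi_{m-1}(u)\psi_m(v)\big)=1.\]
With $\theta'=\theta-\theta_0/2$, define
\begin{align*}
\eta(u)&=\big(2^{m\theta'}\psi_m(u)\eta_m(u),\ 2^{-m\theta'}\chi_{m-1}(u)\eta_m(u)\big)_{m\geq0},\\
\xi(v)&=\big(2^{-m\theta'}\chi_m(v)\xi_m(v),\ 2^{m\theta'}\psi_m(v)\xi_m(v)\big)_{m\geq0}.
\end{align*}
Then $\langle\eta(u),\xi(v)\rangle=\e(u\cdot v)$. The components with the factor $2^{-m\theta'}$ decrease geometrically and uniformly, since $\theta'>\theta_0/2$. The others have norm at most $C2^{m\theta}$. At a point $u$, at most three of the $\psi_m(u)$ are nonzero, and these satisfy $2^m\leq4(1+|u|)$. The bounds and the continuity follow.
\end{proof}

\begin{prop}\label{prop:upper} Let $\rho\colon G\to\SL_d(\R)$ be a continuous homomorphism with unbounded image, and let $R>0$ satisfy $\|\rho(g)\|\leq e^{R\ell(g)}$ for all $g$. Then $s(G,X)\leq R(2d^2+2)\ep(X)$.
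\end{prop}
\begin{proof} Suppose that $(G,\ell)$ has $(*_{\{Y\}})$ with first exponent $s>R(2d^2+2)\ep(X)$, and with measures $m_n$. Apply Lemma \ref{lem:kernel} on $M_d(\R)=\R^{d^2}$, with $\theta=s/R$. For $Z\in M_d(\R)$, define a two-step representation on $(\C,Y,\C)$ by
\[\pi_0(g)=\xi(\rho(g)),\qquad\pi_1(g)=\eta\big((Z\rho(g))^{\mathsf T}\big).\]
It satisfies $\pi(g)=\e(\operatorname{Tr}(Z\rho(g)))$ and $\|\pi_i(g)\|\leq C(1+|Z|)^\theta e^{s\ell(g)}$.

By \eqref{eq:cauchy}, the Fourier transforms of the probability measures $\rho_*(m_n)$ converge locally uniformly on $M_d(\R)$. By L\'evy's continuity theorem, these measures converge weakly to a probability measure $\nu$. It is carried by the closed set $\SL_d(\R)$, and by \eqref{eq:inv} it is invariant under left multiplication by $\rho(G)$.

Take a compact set $\Omega\subset\SL_d(\R)$ with $\nu(\Omega)>\frac12$. Every translate $\rho(g)\Omega$ meets $\Omega$. So $\rho(G)\subset\Omega\Omega^{-1}$ is bounded, a contradiction.
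\end{proof}

\begin{proof}[End of proof of Theorem \ref{thm:rate}] A noncompact connected Lie group $G$ with property (T) is not amenable, so it has a noncompact simple quotient. Let $\rho$ be the adjoint representation of this quotient. Its image is a closed noncompact subgroup of some $\SL_d(\R)$.

The restriction of $\rho$ to a lattice $\Gamma$ is also unbounded. Otherwise $\rho(G)/\overline{\rho(\Gamma)}$ would carry an invariant probability measure and have compact stabilizers, and $\rho(G)$ would have finite Haar measure. So Proposition \ref{prop:upper} applies both to $G$ and to $\Gamma$.
\end{proof}

\end{document}
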